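\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\m}{\mathbf{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\title{Maximality of vacuum Cauchy developments\\ below Lipschitz regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a smooth solution of the Einstein vacuum equations cannot break down inside the Cauchy development of its data while the metric stays locally Lipschitz, or merely in $W^{1,p}_{\loc}$ for a finite $p$ depending only on the dimension. In every extension of this regularity, the maximal smooth development is the entire Cauchy development of the initial hypersurface. No gauge, symmetry or smallness is assumed, and the extension need not satisfy any field equation or energy condition. The proof uses (1) coordinates which are elliptic in all spacetime directions and in which the equations obey a null condition, and (2) a self-improving trilinear estimate which replaces the usual $L^1L^\infty$-bound on the connection.
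\end{abstract}
\emph{MSC2020:} 83C75; 83C05, 35Q76, 53C50\\
\emph{Keywords:} Singularities, low regularity, inextendibility, breakdown criterion, null condition

\tableofcontents

\section{Introduction}

The theorems of Penrose \cite{Pen} and Hawking \cite{Haw} show that large classes of spacetimes are geodesically incomplete, but they do not say what goes wrong. Hawking and Ellis \cite[Sec.\ 8.4]{HE} pointed out a harmless possibility: the smooth solution might end only because the metric loses some differentiability. This is what happens in gas dynamics, where a shock destroys smoothness but not the flow \cite{Chr}. Understanding whether the predicted singularities are of this kind is a long-standing problem, see \cite{Cla}.

One response has been to lower the regularity in the singularity theorems themselves. This was done for $C^{1,1}$-metrics in \cite{KSSV} and for $C^1$-metrics in \cite{Gra}. Calisti, Graf, Hafemann, Kunzinger and Steinbauer \cite{CGHKS} reached Lipschitz metrics for Hawking's theorem. There are also versions for H\"older metrics with $L^p$-curvature \cite{KRSV} and synthetic versions \cite{CM,CMM}. These results show that a rough spacetime obeying an energy condition is still incomplete somewhere. They leave open whether the place at which the \emph{smooth} solution ends is singular, or whether the Cauchy development can go on from there with a rough metric.

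Here we settle this question in vacuum, for Lipschitz metrics and somewhat beyond. Let $(M,g)$ be the maximal smooth development of vacuum data on $\Sigma$, in any dimension $n\ge3$. Let $(\tilde M,\tilde g)$ be any extension with $\tilde g\in W^{1,p}_{\loc}$, where $p\ge p_0(n)$. We prove that \emph{every point of $\tilde M\setminus M$ lies on an inextendible causal curve which never meets $M$} (Theorem \ref{thm:main}). So $M$ is the whole Cauchy development of $\Sigma$ in $\tilde M$, and such an extension can only be attached along a Cauchy horizon. In particular, it can never be attached along a spacelike boundary. As a breakdown criterion, the result says that a smooth vacuum solution continues as long as its Christoffel symbols are in $L^p$ of spacetime in some nondegenerate coordinates (Theorem \ref{thm:cont}).

Two lines of earlier work are closest. The first concerns continuation criteria. Classically one needs $\partial g\in L^1_tL^\infty_x$ in wave coordinates. In dimension four and for foliations of constant mean curvature, Anderson \cite{And} assumes bounded curvature. Klainerman and Rodnianski \cite{KR} assume that the deformation tensor of the unit normal is bounded, and Wang \cite{Wan} that it lies in $L^1_tL^\infty_x$. The bounded $L^2$-curvature theorem \cite{KRS,Czi} trades such pointwise bounds for a second derivative. To our knowledge, no previous criterion for general vacuum spacetimes uses only first derivatives in a space $L^p$ with $p<\infty$. The second line concerns low-regularity inextendibility \cite{Sb18,Sb22,LS}. Those theorems also reach null boundaries or continuous extensions, but they rely on detailed knowledge of the solution near its boundary. We assume no such knowledge.

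\medskip
There are two difficulties. First, wave coordinates for a metric in $W^{1,p}$ are too rough to be useful. We instead impose a Euclidean divergence condition on the metric, which is an elliptic system for the coordinates. The Einstein equations then imply both a wave equation and the wave coordinate condition, up to quadratic errors.

Second, a wave of frequency $\rho$ may amplify higher frequencies at the rate $\rho^{n/p}$, and any positive power would be fatal for an energy estimate. We gain a fixed negative power of $\rho$ from oscillation. Three waves can resonate only if their frequencies are null and parallel, and in our coordinates the interaction vanishes in that case. To use this when $\rho$ is much smaller than the other two frequencies, one has to know that the fast waves follow the light rays accurately over the distance $1/\rho$. This information is another instance of the estimate being proved, so the argument closes by absorption.

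The idea that a null condition can lower the control norm of a quasilinear wave equation is known from the work of Ai, Ifrim and Tataru \cite{AIT} on timelike minimal surfaces. Trilinear null structures of the Einstein equations were exploited by Ionescu and Pausader \cite{IP} and by Huneau and Luk \cite{HL}, in wave gauges.

\medskip
Our result has definite limits. The exponent $p_0(n)$ is of order $n^3$, and we have not tried to optimise it. Cauchy horizons are not treated, and indeed the Kerr and Taub--NUT solutions extend smoothly across them. We do not consider matter fields, nor the regularity or uniqueness of weak solutions.

\medskip
Section \ref{sec:pre} collects what we need on maximal developments, on the Ricci tensor in coordinates, and on frequency decompositions. Section \ref{sec:est} contains the main analytic step, an almost conservation law for the energy at each frequency. In Section \ref{sec:reg} we deduce scale-invariant bounds near a spacelike boundary. The main results are stated and proved in Section \ref{sec:main}.

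\section{Preliminaries}\label{sec:pre}

A spacetime is a connected smooth manifold of dimension $n\ge3$ with a continuous, time-oriented Lorentzian metric. Causal curves are locally Lipschitz. A temporal function is a smooth function with timelike gradient which increases to the future. We call a smooth metric \emph{vacuum} if $\Ric[g]=\Lambda g$, where $\Lambda\in\R$ is arbitrary. On $\R^n$ we write $x=(x^0,\bar x)$, $\m$ for the Minkowski metric, $B_r$ for the Euclidean ball about $0$, and $\jb{y}=1+|y|$.

\subsection{Maximal developments and their extensions}

A \emph{development} of smooth vacuum data on a connected manifold $\Sigma$ is a smooth vacuum spacetime which contains $\Sigma$ as a spacelike Cauchy hypersurface inducing these data. By \cite{CBG} (see also \cite{Sb16}) there is a \emph{maximal} development. Every other development embeds into it isometrically, fixing $\Sigma$ and the time orientation.

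\begin{defi}[Extensions]
Let $n<p\le\infty$. An \emph{extension of class $W^{1,p}$} of $(M,g)$ is a spacetime $(\tilde M,\tilde g)$ with $\tilde g\in W^{1,p}_{\loc}$ which contains $M$ as an open submanifold, with $\tilde g|_M=g$. The \emph{Cauchy development} $D(\Sigma)$ is the set of $q\in\tilde M$ such that every inextendible causal curve through $q$ meets $\Sigma$.
\end{defi}

The case $p=\infty$ is that of locally Lipschitz extensions. We will need the well-known fact that maximality is a local property.

\begin{lem}[Locality of maximal developments]\label{lem:local}
Let $(M,g)$ be a maximal development, and let $S\subseteq M$ be the interior of a compact, acausal, smooth spacelike $(n-1)$-disc. Then every development of the data induced on $S$ embeds isometrically into $M$, fixing $S$ and the time orientation.
\end{lem}

\begin{proof}
By \cite[Thm.\ 1.1]{BS} the disc is part of a smooth spacelike Cauchy hypersurface $\Sigma'$. The Cauchy development $D$ of $S$ in $M$ is open \cite[Lem.\ 14.43]{ONe}. It is a development of $S$, hence an open subset of the maximal development $N$ of $S$. Glue $M$ and $N$ along $D$ to obtain $M'$.

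To see that $M'$ is Hausdorff, let $x_j\in D$ converge to $a$ in $M$ and to $b$ in $N$. We may assume $x_j\in J^+(S)$. Pick $b^+\gg b$ in $N$. The set $\mathcal K=J_N^-(b^+)\cap S$ is compact, and it contains $J_M^-(x_j)\cap\Sigma'$ for large $j$. Every point of $J^-_M(a)\cap\Sigma'$ is a limit of points in these sets, so it lies in $\mathcal K\subseteq S$. Hence $a\in D$, and $a=b$.

Let $\gamma$ be an inextendible causal curve in $M'$. Each component of $\gamma^{-1}(M)$ or $\gamma^{-1}(N)$ gives an inextendible curve in $M$ or $N$, and so meets $\Sigma'$. Moreover, $\Sigma'$ separates $M'$ and is crossed only from past to future. So $\gamma$ meets $\Sigma'$ exactly once, $\gamma^{-1}(M)$ is nonempty and connected, and $\gamma$ meets $\Sigma$ exactly once. Thus $M'$ is a development of $\Sigma$ containing $M$, and $M'=M$ by maximality.
\end{proof}

For a closed set $Z$ and $q\in Z$, the contingent cone $T_qZ$ consists of the limits, in a chart, of sequences $t_j(q_j-q)$ with $t_j>0$, $q_j\in Z$ and $q_j\to q$. The viability theorem \cite[Ch.\ 4, Sec.\ 2, Thm.\ 1]{AC} concerns an upper semicontinuous set-valued map $F$ with compact convex values. It states that if $F(q)\cap T_qZ\neq\emptyset$ for all $q\in Z$, then from each point of $Z$ there starts a local solution of $\dot x\in F(x)$ which stays in $Z$.

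\subsection{The Ricci tensor in elliptic coordinates}

In a chart we write $G=g^{-1}$ and $\Box=\partial_\alpha G^{\alpha\beta}\partial_\beta$, acting on components. We set $(v\odot w)_{\alpha\beta}=v_\alpha w_\beta+v_\beta w_\alpha$ and $\Gamma_\gamma=G^{\alpha\beta}(\partial_\alpha g_{\beta\gamma}-\frac12\partial_\gamma g_{\alpha\beta})$. Comparing second derivatives shows that
\begin{equation}\label{eq:ric}
2\Ric[g]=-\Box g+\partial\odot\Gamma+Q(g)(\partial g,\partial g),
\end{equation}
where $Q(g)$ is a symmetric bilinear map depending smoothly on $g$. The principal symbol of $2\Ric$ is
\[
R(\xi)h=G(\xi,\xi)h-\xi\odot W(\xi)h,\qquad\text{where}\quad W(\xi)h=h(\xi^\sharp,\cdot)-\tfrac12(\tr_gh)\,\xi .
\]
For $\xi\ne0$ the map $W(\xi)$ is onto, because trace reversal is bijective for $n\geq3$.

Let $\pi=I-\xi\xi^T/|\xi|^2$ be the Euclidean projection onto $\ker\xi$, and put $\Pi(\xi)h=\pi h\pi$. This symbol does not depend on $g$. It annihilates exactly those $h$ which vanish on $\ker\xi\times\ker\xi$, in particular all $\xi\odot v$. Also, $h-\Pi(\xi)h$ is a linear function of the Euclidean contraction $\sum_\alpha\xi_\alpha h_{\alpha\beta}$.

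\begin{lem}[Null structure]\label{lem:null}
If $\xi\neq 0$ is null and $h_1,h_2\in\ker W(\xi)$, then
\[
h_1(\xi^\sharp,\xi^\sharp)=0\qquad\text{and}\qquad\Pi(\xi)\,Q(g)(\xi\otimes h_1,\xi\otimes h_2)=0 .
\]
\end{lem}

\begin{proof}
For the first claim, contract $W(\xi)h_1$ with $\xi$. For the second, note that \eqref{eq:ric} is covariant under linear changes of coordinates, so we may take $\xi=dx^0$. Consider a metric depending only on $x^0$, with $h=\partial_0g$. For $i,j\ge1$ we have $\partial_i\Gamma_j=0$ and
\[
\Gamma^\alpha_{i\beta}=\tfrac12(\xi_\beta h_i{}^\alpha-\xi^\alpha h_{i\beta}),\qquad \Gamma^\alpha_{\alpha\beta}=\tfrac12\xi_\beta\,\tr_gh .
\]
Inserting this into $\Ric_{ij}=\partial_0\Gamma^0_{ij}+\Gamma^\alpha_{\alpha0}\Gamma^0_{ij}-\Gamma^\alpha_{i\beta}\Gamma^\beta_{j\alpha}$ gives
\[
Q(g)(\xi\otimes h,\xi\otimes h)_{ij}=G(\xi,\xi)\big(h_i{}^\alpha h_{\alpha j}-\tfrac12(\tr_gh)h_{ij}\big)-(W(\xi)h)_i\,(W(\xi)h)_j .
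\]
Polarisation finishes the proof.
\end{proof}

\begin{lem}[Elliptic coordinates]\label{lem:gauge}
Let $B$ be a ball, $n<p<\infty$, and let $\|g-\m\|_{W^{1,p}(B)}$ be small enough. Then there are coordinates $y$ with $\|y-\mathrm{id}\|_{W^{2,p}(B)}\le C\|g-\m\|_{W^{1,p}(B)}$ in which the components of $g$ satisfy
\begin{equation}\label{eq:gauge}
\textstyle\sum_\alpha\partial_\alpha g_{\alpha\beta}=0 .
\end{equation}
These coordinates are smooth on every open set on which $g$ is smooth.
\end{lem}

\begin{proof}
Put $H=(Dy)^{-1}$. In the original coordinates, the left-hand side of \eqref{eq:gauge} is $\sum_\alpha H^c_\alpha\,\partial_c(g_{ab}H^a_\alpha H^b_\beta)$. Since $W^{1,p}(B)$ is an algebra, this is a smooth map of $(y,g)\in W^{2,p}\times W^{1,p}$ into $L^p$ near $(\mathrm{id},\m)$. Its derivative in $y$ at that point is
\[
X\mapsto-\textstyle\sum_\alpha\partial_\alpha(\partial_\alpha X_\beta+\partial_\beta X_\alpha),\qquad X_\beta=\m_{\beta\gamma}X^\gamma .
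\]
This is a Lam\'e operator, hence an isomorphism $W^{2,p}\cap W_0^{1,p}\to L^p$ \cite{ADN}. The implicit function theorem yields $y$, which is $C^1$-close to the identity. It solves a quasilinear elliptic system whose principal coefficients are smooth functions of $g$ and $Dy$. The last claim therefore follows from interior Schauder theory \cite{ADN}.
\end{proof}

\subsection{Frequency decomposition}

The letters $\lambda,\mu,\nu,\rho$ denote numbers in $\{1,2,4,\dots\}$. We use the standard Littlewood--Paley decomposition $f=\sum_\lambda f_\lambda$ in all $n$ variables. For $\lambda\ge2$ we have $f_\lambda=\varphi(D/\lambda)f$, where $D=-i\partial$ and $\varphi$ is supported in $\frac12\le|\xi|\le2$. Translates are denoted by
\[
f_{\lambda,y}(x)=f_\lambda(x+y/\lambda).
\]
We use three standard facts from \cite[Ch.\ 2]{BCD}.
\begin{itemize}
\item \emph{Bernstein's inequality.} For $m\in C_c^\infty$ and $q\le r$ we have $\|m(D/\lambda)f\|_{L^r}\lesssim\lambda^{n/q-n/r}\|f\|_{L^q}$.
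\item \emph{Moser's inequality.} For $s>0$, smooth $F$ with $F(0)=0$, and bounded $u$, we have $\sup_\lambda\lambda^s\|F(u)_\lambda\|_{L^2}\le C\sup_\lambda\lambda^s\|u_\lambda\|_{L^2}$. Here $C$ depends on $u$ only through $\|u\|_{L^\infty}$.
\item \emph{Pseudolocality.} Let $f$ be a finite sum of derivatives of $L^q$-functions, and suppose $f$ vanishes on an open set. Then $m(D/\lambda)f$ and its derivatives are $O(\lambda^{-N})$ for every $N$, uniformly on compact subsets of that set. This is the rapid decay of the kernel.
\end{itemize}

\section{Energy estimates}\label{sec:est}

We fix the following numbers for the rest of the paper:
\begin{equation}\label{eq:numbers}
k=2n+5,\quad\delta=\frac1{16k+2},\quad\kappa=\frac{\delta}{2k+8},\quad p_0=\frac n\kappa,\quad s=2n+4 .
\end{equation}
In this section $p=p_0$, and implicit constants depend only on $n$ and on fixed auxiliary functions. We consider $g=\m+u$ with $u\in C_c^\infty(B_5)$. We assume that for some small $\eps>0$ and some $A\ge1$,
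\begin{gather}
\|u\|_{W^{1,p}}\le\eps,\qquad\|u_\lambda\|_{L^2}\le a_\lambda:=A\lambda^{-s}\quad\text{for all }\lambda,\label{eq:h1}\\
\Ric[g]=\Lambda g\quad\text{and}\quad\textstyle\sum_\alpha\partial_\alpha u_{\alpha\beta}=0\quad\text{on }B_4,\qquad|\Lambda|\le\eps .\label{eq:h2}
\end{gather}
The energy current of a scalar function $f$ is
\[
E^\alpha[f]=2G^{\alpha\beta}\partial_\beta f\,\partial_0f-\delta^\alpha_0\,G(\partial f,\partial f).
\]
The aim of the section is the following almost conservation law. A direct energy estimate would have an additional factor $\lambda^\kappa$ on the right-hand side.

\begin{prop}[Almost conservation of energy]\label{prop:energy}
Assume \eqref{eq:h1} and \eqref{eq:h2} with $\eps\le\eps_0(n)$. Then for every component $f$ of $u_\lambda$ and every $c\in C_c^\infty(B_1)$,
\[
\Big|\int E^\alpha[f]\,\partial_\alpha c\,dx\Big|\lesssim(\eps+\lambda^{-1/2})\,\lambda^2a_\lambda^2\,\|c\|_{C^2}.
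\]
\end{prop}

\subsection{Freezing the coefficients}

By Morrey's inequality $\|u\|_{C^{1-\kappa}}\lesssim\eps$, so $\|u_\lambda\|_{L^\infty}\lesssim b_\lambda:=\eps\lambda^{\kappa-1}$. We track both bounds with the norm
\[
\|f\|_\lambda=b_\lambda^{-1}\|f\|_{L^\infty}+a_\lambda^{-1}\|f\|_{L^2},
\]
and write $\|f\|_{\lambda,B}$ for its restriction to a ball $B$. By Moser's inequality, $\|(F(u)-F(0))_\lambda\|_\lambda\lesssim1$ for smooth $F$. Part (i) of the next lemma is a commutator estimate of Friedrichs type, compare \cite[Lem.\ 3.3]{CGHKS}.

\begin{lem}[Commutators and products]\label{lem:freeze}
Let $F$ be smooth, $V=F(u)\partial u$, and $m\in C_c^\infty(\R^n\setminus\{0\})$. Then
\begin{itemize}
\item[(i)] $\|m(D/\lambda)V-F(u)\,m(D/\lambda)\partial u\|_\lambda\lesssim\lambda^\kappa$, and $\|V_\lambda\|_\lambda\lesssim\lambda$;
\item[(ii)] $\|m(D/\lambda)(V\,\partial u)\|_\lambda\lesssim\lambda^{1+\kappa}$.
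\end{itemize}
\end{lem}

\begin{proof}
(i) The commutator is bounded pointwise by $C\eps\int\lambda^n|\check m(\lambda z)|\,|z|^{1-\kappa}|\partial u(x-z)|\,dz$. By H\"older's inequality this is $O(\eps^2\lambda^{2\kappa-1})$.

For the $L^2$-bound, split $F(u)-F(0)=F_<+F_>$ at a small multiple of the frequency $\lambda$. Only frequencies $\sim\lambda$ of $u$ contribute to the commutator with $F_<$. That commutator is therefore $O(\lambda^{-1}\|\partial F_<\|_{L^\infty}\lambda a_\lambda)=O(\lambda^\kappa a_\lambda)$. The two terms with $F_>$ are bounded by
\[
\|F_>\|_{L^\infty}\,\lambda a_\lambda+\lambda^\kappa\|F_>\|_{L^2}\|\partial u\|_{L^p}\lesssim\lambda^\kappa a_\lambda ,
\]
where we used Bernstein's inequality. The bound on $V_\lambda$ follows for $\lambda\geq2$, and is immediate for $\lambda=1$.

(ii) The $L^\infty$-bound is Bernstein's inequality, starting from $L^{p/2}$. For the $L^2$-bound, one of the two factors must have frequency $\gtrsim\lambda$. Estimate that factor in $L^2$ and the other in $L^p$, and apply Bernstein's inequality again.
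\end{proof}

Let $G(D,D)$, $W(D)$ and $R(D)$ be the differential operators whose coefficients are evaluated at $g(x)$ and placed on the left. The next lemma shows that the wave equation and the wave coordinate condition both hold with relative error $\lambda^{\kappa-1}$.

\begin{lem}[Approximate linear equations]\label{lem:linear}
For $\lambda\ge2$ and $y\in\R^n$,
\[
\|G(D,D)u_{\lambda,y}\|_{\lambda,B_1}\lesssim\jb y\lambda^{1+\kappa},\qquad\|W(D)u_{\lambda,y}\|_{\lambda,B_1}\lesssim\jb y\lambda^{\kappa}.
\]
\end{lem}

\begin{proof}
By \eqref{eq:ric}, the Ricci tensor is a sum of terms $\partial(F(u)\partial u)$ and $F(u)\,\partial u\,\partial u$. So Lemma \ref{lem:freeze}, \eqref{eq:h2} and pseudolocality give, for every fixed $m\in C_c^\infty(\R^n\setminus\{0\})$,
\[
\|R(D)m(D/\lambda)u\|_{\lambda,B_3}\lesssim\lambda^{1+\kappa}.
\]
Likewise, $(1-\Pi(D))m(D/\lambda)u$ and its derivatives are $O(\eps\lambda^{-N})$ on $B_3$. Now use the identities
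\[
G(\xi,\xi)h=\Pi(\xi)R(\xi)h+G(\xi,\xi)(h-\Pi(\xi)h),\qquad\xi\odot W(\xi)h=G(\xi,\xi)h-R(\xi)h .
\]
The entries of $\Pi(\xi)$, and those of a homogeneous left inverse of $v\mapsto\xi\odot v$, are independent of $g$ and can be absorbed into $m$. This proves both claims on $B_3$ for $y=0$.

For $|y|\le\lambda$, translate and use $|g(x+y/\lambda)-g(x)|\lesssim\jb y\lambda^{\kappa-1}$. For $|y|\ge\lambda$ the trivial bounds $\lambda^2$ and $\lambda$ suffice.
\end{proof}

\subsection{The trilinear estimate}

Let $\mathcal A=\{\frac14\le|\xi|\le4\}$. The first lemma treats almost parallel frequencies. It is in the spirit of the bilinear multiplier bounds of \cite{GHS}.

\begin{lem}[Almost parallel frequencies]\label{lem:parallel}
Let $0<\theta\le1$. Suppose that $z(\eta,\xi)$ is supported in $\{\eta,\xi\in\mathcal A:\ |\eta\wedge\xi|\le2\theta\}$ and that $|\partial^\gamma z|\le C_\gamma\theta^{1-|\gamma|}$. For $\rho\le\mu$, the bilinear operator $Z$ with symbol $z(\xi_1/\rho,\xi_2/\mu)$ satisfies
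\[
\|Z(f_1,f_2)\|_{L^2}\lesssim\theta^{1/2}\|f_1\|_{L^\infty}\|f_2\|_{L^2}.
\]
\end{lem}

\begin{proof}
Put $\ell=(\theta\rho)^{-1}$. For fixed $\xi_2$ the symbol is $O(\theta)$ and is supported in a set of measure $O(\theta^{n-1}\rho^n)$. So its $L^2$-norm in $\xi_1$ is $O(\theta^{1/2}\ell^{-n/2})$. Pair $Z(f_1,f_2)$ with $f_3$, and apply the Cauchy--Schwarz inequality to $z\hat f_2(\xi_2)$ and $\hat f_1(\xi_1)\hat f_3(-\xi_1-\xi_2)$. This gives
\begin{equation}\label{eq:cs}
\|Z(f_1,f_2)\|_{L^2}\lesssim\theta^{1/2}\ell^{-n/2}\|f_1\|_{L^2}\|f_2\|_{L^2}.
\end{equation}

Multiplying the kernel of $Z$ by $(x-x_1)/\ell$ or $(x-x_2)/\ell$ applies $\theta\rho\,\partial_{\xi_1}$ or $\theta\rho\,\partial_{\xi_2}$ to the symbol. Since $\rho\le\mu$, this preserves our assumptions. For $i\in\mathbb Z^n$ let $1_i$ be the indicator function of the cube $\ell(i+[0,1)^n)$. Write
\[
i-j=(x-x_1)/\ell-(x/\ell-i)+(x_1/\ell-j),
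\]
and similarly for $i-l$ and $x_2$. Multiplying out powers of these identities and using \eqref{eq:cs}, we obtain
\[
\|1_iZ(1_jf_1,1_lf_2)\|_{L^2}\lesssim\theta^{1/2}\jb{i-j}^{-n-1}\jb{i-l}^{-n-1}\|f_1\|_{L^\infty}\|1_lf_2\|_{L^2}.
\]
Now sum over $j$ and apply Young's inequality in $l$.
\end{proof}

The next quantity measures how well the pieces of $u$ solve the wave equation in a weak sense. Let $K$ be the least constant such that
\begin{equation}\label{eq:K}
\Big|\int c\,f'\,\Box f\,dx\Big|\le KL^2\|c\|_{C^{1/2}}\,\lambda\,a_\lambda a_{\lambda'},\qquad L:=\jb y+\jb{y'}+\frac\lambda{\lambda'}+\frac{\lambda'}\lambda .
\end{equation}
This is required for all $\lambda,\lambda',y,y'$, all components $f$ of $u_{\lambda,y}$ and $f'$ of $u_{\lambda',y'}$, and all complex $c\in C^{1/2}(\R^n)$ vanishing outside $B_1$. Since $u\in C_c^\infty$, we have $K<\infty$. We will show that $K\lesssim1$. The constant enters through the following identity, which is an integration by parts:
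\begin{equation}\label{eq:green}
2\int G(\partial\phi,\partial f)f'=\int\phi\,(f\Box f'-f'\Box f)+\int G(\partial\phi,\partial(ff')).
\end{equation}

A \emph{symbol} is a smooth function $\n(g,\eta,\xi)$, defined for $g$ near $\m$ and $\eta,\xi\in\mathcal A$, whose values are complex bilinear forms on symmetric matrices. We call it \emph{null} if $\n(g,\eta,\xi)(h_1,h_2)=0$ whenever $\eta$ and $\xi$ are parallel and $g$-null and $W(\eta)h_1=W(\xi)h_2=0$.

For $\rho,\mu\ge2$, let $\n[\rho,\mu]$ be the result of applying the bilinear operator with symbol $\n(g(x),\xi_1/\rho,\xi_2/\mu)$ to $(u_\rho,u_\mu)$. Multiply $\n$ by a fixed cut-off equal to $1$ for $\frac12\le|\eta|,|\xi|\le2$, and take the Fourier transform in $(\eta,\xi)$. This gives
\begin{equation}\label{eq:expand}
\begin{gathered}
\n[\rho,\mu](x)=\iint\hat\n(g(x),y_1,y_2)\big(u_{\rho,y_1}(x),u_{\mu,y_2}(x)\big)\,dy_1dy_2,\\
\iint(\jb{y_1}+\jb{y_2})^2\,\|\hat\n(\cdot,y_1,y_2)\|_{C^1}\,dy_1dy_2\lesssim\|\n\|_{C^{k-1}}.
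\end{gathered}
\end{equation}
The obvious bound is thus $\|\n[\rho,\mu]\|_{L^2}\lesssim\|\n\|_{C^{k-1}}b_\rho a_\mu$. For null symbols we gain a power of the lower frequency.

\begin{lem}[Trilinear estimate]\label{lem:tri}
Let $\n$ be null and $2\le\rho\le\mu$. Let $f'$ be a component of $u_{\lambda',y'}$, let $c$ be as in \eqref{eq:K}, and put $L'=\jb{y'}+\mu/\lambda'+\lambda'/\mu$. Then
\[
\Big|\int c\,f'\,\n[\rho,\mu]\,dx\Big|\lesssim(1+K)\,\rho^{-\delta}(L')^3\,\|\n\|_{C^k}\|c\|_{C^{1/2}}\;b_\rho a_\mu a_{\lambda'}.
\]
\end{lem}

\begin{proof}
We normalise $\|\n\|_{C^k}=\|c\|_{C^{1/2}}=1$, and state all bounds as multiples of $b_\rho a_\mu a_{\lambda'}$.

\textbf{Step 1.} \emph{Decomposition of the symbol.} Since $W(\xi)$ is onto, the Euclidean projection $\Theta(\xi)$ onto its kernel is smooth in $(g,\xi)$. Also, $h-\Theta(\xi)h$ is a linear function of $W(\xi)h$ with smooth coefficients. The symbol $\n(\Theta(\eta)\,\cdot\,,\Theta(\xi)\,\cdot\,)$ vanishes on the set $\{\eta\wedge\xi=0,\ G(\xi,\xi)=0\}$. Where $\xi_\alpha\ne0$, this set is cut out by the functions $G(\xi,\xi)$ and $(\eta\wedge\xi)_{\alpha\beta}$, $\beta\ne\alpha$, whose differentials are independent. By Hadamard's lemma and a partition of unity,
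\[
\n=\n_1(W(\eta)\,\cdot\,,\cdot\,)+\n_2(\,\cdot\,,W(\xi)\,\cdot\,)+G(\xi,\xi)\,\n_3+(\eta\wedge\xi)_{\alpha\beta}\,\n^{\alpha\beta},
\]
with coefficients bounded in $C^{k-1}$.

Let $\chi_\theta=\chi(|\eta\wedge\xi|/\theta)$, where $\chi$ is smooth, $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. Denote $G(\eta,\eta)$, $G(\xi,\xi)$, $G(\eta,\xi)$ by $P_1,P_2,P_3$. If $|\eta\wedge\xi|\ge\theta$, the plane spanned by $\eta$ and $\xi$ contains a Euclidean unit covector $\omega=a\eta+b\xi$ with $\omega_0=0$ and $|a|+|b|\lesssim\theta^{-1}$. As $G(\omega,\omega)\ge\frac12$, it follows that $\sum P_j^2\gtrsim\theta^4$. Hence
\[
1-\chi_\theta=\sum_iP_i\cdot\frac{(1-\chi_\theta)P_i}{\sum_jP_j^2},
\]
and the fractions have $C^{k-1}$-norm $O(\theta^{-4k})$.

Altogether, $\n$ is the sum of $\chi_\theta\,(\eta\wedge\xi)_{\alpha\beta}\,\n^{\alpha\beta}$ and of five further terms. These contain the factors $W(\eta)$, $W(\xi)$, $P_1$, $P_2$ and $P_3$, respectively, and their coefficients are $O(\theta^{-4k})$ in $C^{k-1}$. In each term we expand the coefficient by \eqref{eq:expand}. By Lemma \ref{lem:parallel}, the term with $\chi_\theta$ contributes $O(\theta^{1/2})$. By Lemma \ref{lem:linear}, the terms with $W(\eta)$, $W(\xi)$, $P_1$ and $P_2$ contribute $O(\theta^{-4k}\rho^{\kappa-1})$.

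\textbf{Step 2.} \emph{The factor $G(\eta,\xi)$.} Let $f_1$ and $f_2$ be components of $u_{\rho,y_1}$ and $u_{\mu,y_2}$. Let $\tilde c$ vanish outside $B_1$, with $\|\tilde c\|_{C^{1/2}}\le1$. We claim that
\begin{equation}\label{eq:transport}
\Big|\int\tilde c\,G(\partial f_1,\partial f_2)f'\Big|\lesssim(1+K)(\jb{y_1}+\jb{y_2})^2(L')^3\,\rho^{1/2}\mu\;b_\rho a_\mu a_{\lambda'}.
\end{equation}
Cut $\tilde c$ off at distance $\sim1/\rho$ from $\partial B_1$, and mollify at that scale. This gives $c_1\in C_c^\infty(B_1)$ with $|\tilde c-c_1|\lesssim\rho^{-1/2}$ and $|\partial^jc_1|\lesssim\rho^{j-1/2}$ for $j=1,2$. The function $\phi=c_1f_1$ satisfies
\[
|\tilde c\,\partial f_1-\partial\phi|+\|\phi\|_{C^{1/2}}\lesssim\rho^{1/2}b_\rho,\qquad|\partial\phi|\lesssim\rho\,b_\rho .
\]
So we may replace $\tilde c\,\partial f_1$ by $\partial\phi$ and apply \eqref{eq:green} with $f=f_2$. The two terms containing $\Box$ are bounded as claimed by \eqref{eq:K}, since $\lambda'\le L'\mu$.

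In the last term of \eqref{eq:green} we replace $G$ by its part $G_{\le\rho}$ of frequency at most $\rho$. As $|G-G_{\le\rho}|\lesssim\rho^{\kappa-1}$, this costs $O(\rho^\kappa(\mu+\lambda'))$. We then integrate by parts. By $|\partial G_{\le\rho}|\lesssim\rho^\kappa$ and Lemma \ref{lem:linear},
\[
|\partial_\alpha(G_{\le\rho}^{\alpha\beta}\partial_\beta\phi)|\lesssim\jb{y_1}\rho^{3/2}b_\rho\le\jb{y_1}\rho^{1/2}\mu\,b_\rho .
\]
This proves \eqref{eq:transport}.

\textbf{Step 3.} \emph{Conclusion.} Apply \eqref{eq:transport} with $\tilde c$ a multiple of $c(x)$ times the transformed coefficient at $(g(x),y_1,y_2)$, and divide by $\rho\mu$. This shows that the term with $P_3$ contributes $O((1+K)(L')^3\theta^{-4k}\rho^{-1/2})$. The choice $\theta=\rho^{-1/(8k+1)}$ gives $\theta^{1/2}=\theta^{-4k}\rho^{-1/2}=\rho^{-\delta}$.
\end{proof}

\subsection{Closing the estimate}

\begin{lem}[Self-improvement]\label{lem:boot}
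With the notation of \eqref{eq:K},
\[
\Big|\int c\,f'\,\Box f\,dx\Big|\lesssim\big(\eps(1+K)+\lambda^{-1}\big)L^2\|c\|_{C^{1/2}}\,\lambda\,a_\lambda a_{\lambda'}.
\]
In particular, $K\lesssim1$ if $\eps$ is small enough.
\end{lem}

\begin{proof}
By H\"older's and Bernstein's inequalities, $\|\Box f\|_{L^2}\lesssim\lambda^2a_\lambda$. This proves the claim if $L\ge\lambda$. So we assume $\lambda\ge2$ and $|y|\le\lambda$.

\textbf{Step 1.} \emph{The equation for $u_{\lambda,y}$.} Let $T=t(D/\lambda)$, where $t(\xi)=e^{iy\cdot\xi}\varphi(\xi)\Pi(\xi)$. By \eqref{eq:h2} and pseudolocality, $u_{\lambda,y}-Tu$ and its derivatives are $O(\eps\lambda^{-N})$ on $B_1$. Moreover, $T(\partial\odot\Gamma)=0$. Write $Q(g)(\partial u,\partial u)=V\partial u$ with $V=Q(g)(\partial u,\cdot)$. Then \eqref{eq:ric} gives, up to an error $O(\eps a_\lambda)$ in $L^2(B_1)$,
\[
\Box u_{\lambda,y}=\sum_{\mu_1,\mu_2}I_{\mu_1\mu_2},\qquad I_{\mu_1\mu_2}=T(V_{\mu_1}\partial u_{\mu_2})+\partial_\alpha[G^{\alpha\beta}_{\mu_1},T]\partial_\beta u_{\mu_2}.
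\]
Put $\rho=\min(\mu_1,\mu_2)$ and $\mu=\max(\mu_1,\mu_2)$. The term $I=I_{\mu_1\mu_2}$ vanishes unless $\mu\ge\lambda/8$.

\textbf{Step 2.} \emph{A bound without gain.} We always estimate the lower frequency in $L^\infty$ and the higher one in $L^2$. We claim that
\begin{equation}\label{eq:nogain}
\|I\|_{L^2}\lesssim\jb y\,\rho\mu\,b_\rho a_\mu=\jb y\,\eps\rho^\kappa\mu a_\mu .
\end{equation}
For the first summand of $I$ this follows from Lemma \ref{lem:freeze}(i). If $\mu_1\le\lambda$, the commutator has frequency $O(\lambda)$. Writing it with the kernel of $T$ replaces $G_{\mu_1}$ by $\partial G_{\mu_1}$ and gains a factor $\jb y/\lambda$, which compensates for $\partial_\alpha$. If $\mu_1>\lambda$, both halves of the commutator have frequency $O(\mu_1)$ and can be estimated separately. This proves \eqref{eq:nogain}.

\textbf{Step 3.} \emph{A bound with gain.} Let $\rho\ge2$. We have
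\[
t\Big(\frac{\xi_2}\lambda\Big)-t\Big(\frac{\xi_1+\xi_2}\lambda\Big)=-\frac{\xi_1}{\lambda}\cdot\int_0^1\partial t\Big(\frac{\xi_2+r\xi_1}\lambda\Big)\,dr .
\]
So $I$ is a sum of constant coefficient bilinear operators applied to $(V_{\mu_1},\partial u_{\mu_2})$ and to $((\partial G)_{\mu_1},\partial u_{\mu_2})$. In the variables $\xi_1/\mu_1$ and $\xi_2/\mu_2$, their symbols have $C^k$-norm $O((L\mu/\lambda)^{k+1})$. We expand them as in \eqref{eq:expand}.

Both $V$ and $\partial G$ are of the form $F(u)\partial u$. By Lemma \ref{lem:freeze}(i) and the H\"older continuity of $u$, we may replace $(F(u)\partial u)_{\mu_1,y_1}$ by $F(u(x))\,\partial u_{\mu_1,y_1}$. The error has $\|\cdot\|_{\mu_1}$-norm $O(\jb{y_1}\mu_1^\kappa)$, which is a relative error $O(\jb{y_1}\rho^{-1/2})$. After this replacement, $I$ becomes the bilinear operator applied to $(u_{\mu_1},u_{\mu_2})$ with symbol
\[
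-t\Big(\frac\xi\lambda\Big)Q(g)(\xi_1\otimes h_1,\xi_2\otimes h_2)+h_1(\xi^\sharp,\xi_2^\sharp)\Big(t\Big(\frac{\xi_2}\lambda\Big)-t\Big(\frac\xi\lambda\Big)\Big)h_2,\qquad\xi=\xi_1+\xi_2 ,
\]
evaluated at $g=g(x)$.

Suppose that $\xi_1$ and $\xi_2$ are parallel and null, and that $W(\xi_i)h_i=0$. Then both summands vanish by Lemma \ref{lem:null}, because $t(\xi/\lambda)$ either is zero or contains the factor $\Pi(\xi)=\Pi(\xi_1)$. So, after exchanging the arguments if $\mu_1>\mu_2$, each component is of the form $\rho\mu\,\n[\rho,\mu]$ with $\n$ null and $\|\n\|_{C^k}\lesssim(L\mu/\lambda)^{k+1}$. Also, $L'\lesssim L\mu/\lambda$. Lemma \ref{lem:tri} now gives
\begin{equation}\label{eq:gain}
\Big|\int c\,f'I\Big|\lesssim(1+K)(L\mu/\lambda)^{k+4}\rho^{-\delta}\;\eps\rho^\kappa\mu a_\mu a_{\lambda'}\|c\|_{C^{1/2}}.
\end{equation}
For $\rho=1$ the same bound follows from \eqref{eq:nogain}.

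\textbf{Step 4.} \emph{Summation.} Take the geometric mean of \eqref{eq:gain}, with weight $1/(k+4)$, and of the bound given by \eqref{eq:nogain}. Since $\delta/(k+4)=2\kappa$, we obtain
\[
\Big|\int c\,f'I\Big|\lesssim\eps(1+K)L^2\,\rho^{-\kappa}\,\frac\mu\lambda\,\mu a_\mu a_{\lambda'}\|c\|_{C^{1/2}}.
\]
As $s>2$, summing over $\rho\ge1$ and $\mu\ge\lambda/8$ proves the estimate. It implies $K\le C\eps(1+K)+C$. The last claim follows because $K<\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:energy}]
Let $\|c\|_{C^2}=1$, and use \eqref{eq:green} with $\phi=c$ and $f'=\partial_0f$. We have $\partial_0f=\lambda\int\psi(y)f(\cdot+y/\lambda)\,dy$ for a fixed Schwartz function $\psi$. So by Lemma \ref{lem:boot}, the terms containing $\Box$ are $O((\eps+\lambda^{-1})\lambda^2a_\lambda^2)$. The last term equals $-\int f\,\partial_0f\,\Box c$. Since $\Box c$ is bounded in $L^p$, this is $O(\lambda^{1+\kappa}a_\lambda^2)$. Finally,
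\[
\int\partial_0c\;G(\partial f,\partial f)=-\int\partial_0c\;f\,\Box f-\int f\,G(\partial\partial_0c,\partial f)=O(\lambda a_\lambda^2),
\]
by \eqref{eq:K} and $K\lesssim1$.
\end{proof}

\section{Regularity near a spacelike boundary}\label{sec:reg}

We now show that a vacuum metric becomes flat at high order under rescaling at a point of a spacelike boundary, provided it has a $W^{1,p_0}$-extension there. The point is to rule out structure on scales much smaller than the distance to the boundary. The absorption argument is modelled on \cite{Sim}. Let
\[
\mathcal C=\{x\in\R^n:\ x^0\le-|\bar x|/20\}.
\]

\begin{prop}[Flatness under rescaling]\label{prop:flat}
Let $g$ be a Lorentzian metric of class $W^{1,p_0}$ near a point $q$, and let $\zeta$ be a temporal function with $\zeta(q)=0$. Suppose that $g$ is smooth and vacuum on $\{\zeta<0\}$. Let $\eps>0$ be small. Then, after multiplying $g$ by a constant, there are $C^1$-coordinates $x\in B_{100}$, centred at $q$, smooth on $\{\zeta<0\}$ and with $\partial_0$ future directed, such that
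\begin{itemize}
\item[(i)] $|g-\m|\le\eps$, and $\zeta<0$ on $\mathcal C\cap B_{100}\setminus\{0\}$;
\item[(ii)] $g_{\alpha\beta}(r\,\cdot)\to g_{\alpha\beta}(0)$ in $C^{n+3}_{\loc}$ of the interior of $\mathcal C$, as $r=2^{-j}\to0$.
\end{itemize}
\end{prop}

\begin{proof}
\textbf{Step 1.} \emph{Coordinates.} Start with a chart in which $g(q)=\m$ and $d\zeta(q)$ is a positive multiple of $dx^0$. Since $p_0>n$, rescaling makes $\|g-\m\|_{W^{1,p_0}(B_{200})}$ and $|\Lambda|$ as small as we like. It also makes $\{\zeta=0\}$ as $C^1$-close to $\{x^0=0\}$ as we like. Apply Lemma \ref{lem:gauge}, and translate $q$ to the origin. Then (i) holds, \eqref{eq:gauge} holds on $B_{100}$, and $|\Lambda|\le\eps$. Moreover, $u=g-\m$ extends from $B_{100}$ to $\R^n$ with $\|u\|_{W^{1,p_0}}\le\eps$.

For small $\tau>0$ put $d(x)=-x^0-|\bar x|/20-\tau$, and define
\begin{equation}\label{eq:A}
A=1+\sup\Big\{(\lambda d(z))^s\,d(z)^{-n/2}\|u_\lambda\|_{L^2(B(z,d(z)/12))}:\ d(z)>0,\ z^0\ge-3,\ \lambda\ge1\Big\}.
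\end{equation}
All these balls lie in one compact set near which $u$ is smooth, so $A<\infty$. We will bound $A$ independently of $\tau$. Implicit constants depend only on $n$, while $C_u$ denotes constants which may depend on $u$ but not on $\tau$. By smoothness and pseudolocality,
\begin{equation}\label{eq:bottom}
|u_\lambda|+|\partial u_\lambda|\le C_u\lambda^{-s}\qquad\text{on }\mathcal C\cap\{-4\le x^0\le-\tfrac14\}.
\end{equation}

\textbf{Step 2.} \emph{The local estimate.} Let $d(z)>0$ and $z^0\ge-1$. Let $r$ be the power of two with $d(z)/40<r\le d(z)/20$, and put $w=u(z+r\,\cdot)$. The ball $B(z,5r)$ is covered by boundedly many of the balls in \eqref{eq:A}. Hence $\|w_\mu\|_{L^2(B_5)}\lesssim A\mu^{-s}$ for all $\mu$.

Choose $\chi\in C_c^\infty(B_5)$ with $\chi=1$ on $B_4$. Then
\begin{equation}\label{eq:besov}
\|(\chi w)_\nu\|_{L^2}\lesssim A\nu^{-s}.
\end{equation}
Indeed, the pieces $w_\mu$ with $\mu\ge\nu/16$ contribute this much. The sum of the others is bounded and interacts only with frequencies $\gtrsim\nu$ of $\chi$.

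So $\chi w$ satisfies \eqref{eq:h1} and \eqref{eq:h2}, with $C\eps$ and $CA$ in place of $\eps$ and $A$. On $B_1$, the difference $(\chi w)_\nu-w_\nu$ and its derivatives are $O(\nu^{-N})$. Scaling back, Proposition \ref{prop:energy} gives
\begin{equation}\label{eq:localenergy}
\Big|\int E^\alpha[f]\,\partial_\alpha c\Big|\lesssim\big(\eps+(\lambda r)^{-1/2}\big)A^2\,r^{n-3}(\lambda r)^{2-2s}\sum_{j\le2}r^j\|\partial^jc\|_{L^\infty}
\end{equation}
for $\lambda r\ge2$, for each component $f$ of $u_\lambda$, and for $c\in C_c^\infty(B(z,r))$.

\textbf{Step 3.} \emph{Absorption.} Fix $z$ and $\lambda$ as in \eqref{eq:A}, put $d=d(z)$, and let $\lambda_0$ be large. If $\lambda d\le\lambda_0$, the expression in \eqref{eq:A} is $O(\lambda_0^s)$. If $z^0\le-\frac12$, it is at most $C_u$ by \eqref{eq:bottom}. Assume that neither is the case, and set
\[
\sigma(x)=\frac{12}d\Big(x^0-z^0+\frac12\sqrt{|\bar x-\bar z|^2+(d/12)^2}\Big),\qquad c(x)=\psi(\sigma(x))\,\omega(x^0).
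\]
Here $\psi$ is smooth, $\psi=1$ on $(-\infty,-5]$, $\psi'<0$ on $(-5,5)$, and $\psi=0$ on $[5,\infty)$. The smooth cut-off $\omega\ge0$ vanishes on $(-\infty,-1]$ and equals $1$ on $[-\frac34,\infty)$.

For small $\eps$ we have $-E^\alpha[f]\partial_\alpha\sigma\ge d^{-1}|\partial f|^2$. On $B(z,d/6)$ we have $|\sigma|\le4$ and $\omega=1$. Using \eqref{eq:bottom} for the term containing $\omega'$, we obtain
\begin{equation}\label{eq:coercive}
d^{-1}\int_{B(z,d/6)}|\partial f|^2\lesssim\Big|\int E^\alpha[f]\,\partial_\alpha c\Big|+C_u\lambda^{-2s}.
\end{equation}

On the support of $c$, the number $v=z^0-x^0+\frac5{12}d$ is at least $\frac12|\bar x-\bar z|$. Hence $d(x)\ge\frac7{12}d+\frac9{10}v$, and $d(x)$ is comparable to $d+|x-z|$ there. The part of the support where $d(x)\sim2^jd$ is therefore covered by boundedly many of the balls from Step 2, with $r\sim2^jd$. Split $c$ by a partition of unity adapted to these balls. For each piece the last sum in \eqref{eq:localenergy} is $O(4^j)$. Since $2s>n+1$, the sum over $j\ge0$ converges. As $d\le1$, \eqref{eq:coercive} becomes
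\[
\int_{B(z,d/6)}|\partial u_\lambda|^2\lesssim\big((\eps+\lambda_0^{-1/2})A^2+C_u\big)\,d^{n}\lambda^2(\lambda d)^{-2s}.
\]
Finally, $u_\lambda=\lambda^{-1}m(D/\lambda)\partial u_\lambda$ for a fixed $m\in C_c^\infty$, and $|\partial u_\lambda|\lesssim\lambda$. So
\[
\|u_\lambda\|_{L^2(B(z,d/12))}\lesssim\lambda^{-1}\|\partial u_\lambda\|_{L^2(B(z,d/6))}+d^{n/2}(\lambda d)^{-s}.
\]
Combining all cases gives
\[
A\le C(\eps+\lambda_0^{-1/2})^{1/2}A+C\lambda_0^s+C_u .
\]
For $\eps$ small and $\lambda_0$ large, depending only on $n$, the first term can be absorbed. Thus $A$ is bounded uniformly in $\tau$.

\textbf{Step 4.} \emph{Conclusion.} Let $\tau\to0$. By \eqref{eq:besov}, the functions $u(r\,\cdot)$ are bounded in $H^{s-1/2}_{\loc}$ of the interior of $\mathcal C$. They converge locally uniformly to $u(0)$. Since $s-\frac12>n+3+\frac n2$, the compact Sobolev embedding gives (ii).
\end{proof}

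\section{Maximality and continuation}\label{sec:main}

We give two versions of the main result. The first concerns arbitrary extensions of a maximal development. The second is a breakdown criterion for a given foliation. In both, $p_0=p_0(n)$ is the number in \eqref{eq:numbers}.

\subsection{Extensions of maximal developments}

\begin{thm}[Maximality in $W^{1,p}$]\label{thm:main}
Let $(M,g)$ be the maximal development of smooth vacuum data on $\Sigma$. Let $(\tilde M,\tilde g)$ be an extension of class $W^{1,p}$ with $p_0\le p\le\infty$. Then:
\begin{itemize}
\item[(i)] There is no point $q\in\tilde M\setminus M$ with a temporal function $\zeta$, defined near $q$, such that $\{\zeta<\zeta(q)\}\subseteq M$.
\item[(ii)] Every point of $\tilde M\setminus M$ lies on an inextendible causal curve which does not meet $M$.
\item[(iii)] $M$ is the Cauchy development $D(\Sigma)$ in $\tilde M$. In particular, if $\Sigma$ is a Cauchy hypersurface of $\tilde M$, then $\tilde M=M$.
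\end{itemize}
\end{thm}

It suffices to treat $p=p_0$. The proof uses the following consequence of Proposition \ref{prop:flat}. For a set $U$ in the domain of $\zeta$ we write $U^-=U\cap\{\zeta<0\}$.

\begin{prop}[Local continuation]\label{prop:cont}
Let $(M,g)$ be a maximal development. Let $\tilde g$ be a $W^{1,p_0}$ Lorentzian metric on a neighbourhood $U_0$ of a point $q$ in some manifold, and let $\zeta$ be a temporal function with $\zeta(q)=0$. Suppose that $(U_0^-,\tilde g)$ is identified with an open subset of $(M,g)$ by a smooth isometry preserving the time orientation. Assume that
\begin{itemize}
\item[(C)] every neighbourhood $U$ of $q$ contains a neighbourhood $V$ such that all causal curves of $M$ with both endpoints in $V^-$ lie in $U^-$.
\end{itemize}
Then $V^-$ is relatively compact in $M$ for some neighbourhood $V$ of $q$.
\end{prop}

\begin{proof}
We use the coordinates and the normalisation of Proposition \ref{prop:flat}. For $r=2^{-j}$ let
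\[
S_r=\{x^0=-r,\ |\bar x|<16r\},
\]
and denote its centre by $o_r$. By (C), for small $r$ all causal curves of $M$ between points of $B_{20r}^-$ stay in the chart, where $x^0$ increases strictly along them. This has two consequences. First, the closure of $S_r$ is acausal in $M$. Second, for $x\in B^-_{r/10}$ the coordinate segment $\gamma_x$ from $o_r$ to $x$ is a timelike curve in $M$, along which the time separation from $S_r$ is at most $2r$.

Now consider the metric $r^{-2}g$, whose cosmological constant is $r^2\Lambda$. By Proposition \ref{prop:flat}(ii), its data on a neighbourhood of the rescaled closed disc converge in $C^{n+3}\times C^{n+2}$ to those of the constant metric $g_{\alpha\beta}(0)$. We apply Cauchy stability and finite speed of propagation for the Einstein equations in wave coordinates \cite[Chs.\ 9, 14, 15]{Rin}. For small $r$ they yield a development of $S_r$ on the set
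\[
N=\{y\in\R^n:\ |\bar y|<16-2|y^0|,\ |y^0|<4\},
\]
with metric uniformly close to $\m$. Here $S_r$ corresponds to $\{y^0=0\}$ and $o_r$ to the origin. By Lemma \ref{lem:local} we may regard $N$ as a subset of $(M,r^{-2}g)$.

A future directed causal curve from $o_r$ stays in the compact set $\mathcal K=\{|\bar y|\le2y^0\le6\}\subseteq N$ until it reaches $y^0=3$. There the $g$-time separation from $S_r$ exceeds $2r$. So no $\gamma_x$ gets that far, and $B^-_{r/10}\subseteq\mathcal K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(i) Suppose that $q$ and $\zeta$ exist, with $\zeta(q)=0$. We verify (C). Given $U$, choose a small $\beta>0$ and a compact set $\mathcal K\subseteq U\cap\{\zeta=-\beta\}$ with the following property: all past directed causal curves starting in $U^-$ close to $q$ stay in $U^-$ until they meet $\mathcal K$. Then $V^-\subseteq J_M^+(\mathcal K)$ for small $V$.

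By global hyperbolicity, $J_M^+(\mathcal K)\cap J_M^-(\mathcal K)$ is a compact subset of $M$. As $q\notin M$, it misses $V$ if $V$ is small. Hence $V^-\cap J_M^-(\mathcal K)=\emptyset$. So a past directed causal curve between two points of $V^-$ never meets $\mathcal K$, and it stays in $U^-$. This is (C).

By Proposition \ref{prop:cont}, some $V^-$ is relatively compact in $M$. This is impossible, since $q\notin M$ lies in its closure.

(ii) Let $Z=\tilde M\setminus M$. We claim that for every $q\in Z$ the cone $T_qZ$ contains a nonzero past directed causal vector. Suppose not, and choose coordinates centred at $q$ with $\tilde g(q)=\m$. By compactness of the set of directions there are $\vartheta\in(0,1)$ and $r>0$ with
\[
Z\cap\overline{B_r}\cap\{x^0\le-\vartheta|\bar x|\}=\{0\}.
\]
Fix $\vartheta'\in(\vartheta,1)$. After decreasing $r$, the function $\zeta=x^0+\vartheta'\sqrt{|\bar x|^2+\beta^2}$ is temporal on $B_r$ for every $\beta>0$. A point $x\in Z\cap\overline{B_r}$ with $\zeta(x)\le\zeta(0)$ satisfies
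\[
-\vartheta|\bar x|\le x^0\le\vartheta'\beta-\vartheta'|\bar x| ,
\]
and so $|x|=O(\beta)$. For small $\beta$ the minimum of $\zeta$ on $Z\cap\overline{B_r}$ is therefore attained inside $B_r$. This contradicts (i) and proves the claim.

In a chart in which $x^0$ is temporal, let $F(x)$ be the set of past directed causal vectors $v$ with $v^0=-1$. This map is upper semicontinuous with compact convex values. By the claim and the viability theorem, a past directed causal curve in $Z$ starts at every point of $Z$. A maximal such curve is past inextendible, since an endpoint would lie in the closed set $Z$ and allow a prolongation. Reversing the time orientation gives a future inextendible curve in $Z$, and we join the two.

(iii) By (ii), $D(\Sigma)\subseteq M$. Conversely, an inextendible causal curve through a point of $M$ contains an inextendible causal curve of $M$, which meets $\Sigma$.
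\end{proof}

For the singularities predicted by Hawking's theorem this gives the following alternative.

\begin{cor}[Hawking singularities in vacuum]
Let $(M,g)$ be the maximal development of smooth vacuum data on $\Sigma$, with $\Lambda\le0$ and mean curvature $H\le\beta<0$ with respect to the future normal. Then every future inextendible timelike geodesic $\gamma$ of $M$ starting on $\Sigma$ has length at most $(n-1)/|\beta|$. In any extension of class $W^{1,p}$ with $p\ge p_0$, either $\gamma$ still has no future endpoint, or it ends on the Cauchy horizon $\partial D(\Sigma)$, at a point of an inextendible causal curve which avoids $M$.
\end{cor}

\begin{proof}
The bound is Hawking's theorem \cite[Thm.\ 14.55A]{ONe}. An endpoint of $\gamma$ lies in $\partial M$, so the rest follows from Theorem \ref{thm:main}.
\end{proof}

The same alternative applies to the incomplete null geodesics which Penrose's theorem produces in a maximal vacuum development.

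\subsection{The breakdown criterion}

\begin{thm}[Continuation with connection in $L^p$]\label{thm:cont}
Let $\Sigma$ be compact and connected, and let $T_-<0<T<\infty$. Let $g$ be a smooth vacuum metric on $(T_-,T)\times\Sigma$ for which $t$ is temporal. Suppose that on $[0,T)\times\Sigma$, with respect to a smooth product background metric,
\begin{itemize}
\item[(i)] $g$ and $g^{-1}$ are bounded, and $g^{-1}(dt,dt)$ is bounded away from $0$;
\item[(ii)] $\partial g\in L^p([0,T)\times\Sigma)$ for some $p\ge p_0$.
\end{itemize}
Then $[0,T)\times\Sigma$ is relatively compact in the maximal development of the data on $\{0\}\times\Sigma$. In particular, the spacetime continues as a smooth vacuum solution.
\end{thm}

\begin{proof}
Since $\Sigma$ is compact, the slices are Cauchy hypersurfaces of $(T_-,T)\times\Sigma$. So this spacetime embeds into the maximal development $M$. Its image is causally convex, because each component of its intersection with an inextendible causal curve of $M$ meets $\{0\}\times\Sigma$.

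By (i), (ii) and Morrey's inequality, $g$ extends continuously to $t=T$ as a Lorentzian metric for which $dt$ is timelike. Reflecting its components in $t=T$ gives a $W^{1,p}$ Lorentzian metric near $\{T\}\times\Sigma$. We apply Proposition \ref{prop:cont} with $\zeta=t-T$ at each point of $\{T\}\times\Sigma$. Condition (C) follows from causal convexity, because by (i) causal curves have uniformly bounded speed when parametrised by $t$. Finitely many of the resulting neighbourhoods cover $\{T\}\times\Sigma$, which proves the claim.
\end{proof}

\begin{rem}[Comparison with known breakdown criteria]
The criteria of \cite{KR,Wan} do not involve the Christoffel symbols of the slices, so they are not special cases of Theorem \ref{thm:cont}. On the other hand, they require dimension four, a particular foliation, and a bound which is pointwise in space. For Lipschitz metrics in dimension four, one may expect a different proof of our results from the Bel--Robinson energy and \cite{KRS,Czi}. That energy estimate uses $\partial g\in L^1_tL^\infty_x$, so it is not available for finite $p$.
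\end{rem}

\end{document}
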